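\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage[compact]{titlesec}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\hint}{hint}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator*{\Ex}{\mathbf{E}}
\newcommand{\INPUT}{\item[\textbf{Input:}]}
\newcommand{\OUTPUT}{\item[\textbf{Output:}]}

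\title{On the Hardness of Planted Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conjectured hardness of finding a clique planted in a random graph underlies impossibility results in game theory, statistics and cryptography. One example is Dughmi's theorem that optimal signaling in zero-sum games is intractable. The evidence for the conjecture itself has consisted mainly of lower bounds against particular families of algorithms.

We derive the hardness of planted clique from the circular security of Ring-LWE, the assumption behind fully homomorphic encryption. Suppose that breaking circular Ring-LWE in dimension $D$ takes time $2^{D^{\alpha}}$ for some $\alpha>1/2$. We show that detecting a planted $k$-clique in $\G(n,\frac12)$ then takes time $2^{(\log n)^{2\alpha-\eps}}$, for every polylogarithmic $k$ and somewhat beyond. As $\alpha$ approaches $1$, this matches the exponent of exhaustive search. In particular, the assumption made by Dughmi follows. Circular security for several keys extends the range to $k=\exp(\exp(\Omega(\sqrt{\log\log n})))$. We prove the corresponding results for hypergraphs of every constant arity.

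The main tool is a ``delivery lemma.'' It sends a separate key-dependent bit to each of a large number of parties, although each party decrypts using only about $\sqrt D$ bits of the key and a common hint of about $\sqrt D$ bits.
\end{abstract}

\section{Introduction}

The planted clique problem asks us to tell an Erd\H{o}s--R\'enyi graph $\G(n,\frac12)$ from one in which $k$ random vertices have been made into a clique \cite{jerrum,kucera}. Once $k\ge 3\log n$, exhaustive search does this in time $n^{O(\log n)}$. Polynomial-time algorithms are known only for $k=\Omega(\sqrt n)$ \cite{aks}. Hardness somewhere in between is a popular hypothesis. Dughmi \cite{dughmi} assumes it for some $k=\omega(\log^2 n)$ in order to show that optimal signaling is intractable, and Hazan and Krauthgamer \cite{hk} assume it for $k=\Theta(\log n)$ in their study of the best Nash equilibrium. Such reductions all lead away from planted clique. This paper gives one that leads to it, from a problem whose statement involves neither graphs nor planted substructures.

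A toy example shows how a clique can arise from encryption. Suppose that $k$ parties hold keys $\pi_1,\ldots,\pi_k$ of $O(\log n)$ bits each, and that any two parties can jointly decrypt a bit addressed to them. Create a vertex $(i,x)$ for every party $i$ and every candidate key $x$, and give each pair of vertices its own random bit. Encrypt to parties $i$ and $j$ the bit belonging to the pair $(i,\pi_i),(j,\pi_j)$. Now join $(i,x)$ to $(j,x')$ if decrypting with $x$ and $x'$ returns the bit of that pair. The true keys form a clique. Every other edge is a fair coin, because its bit was never encrypted. Had we encrypted zeros instead, all edges would be fair coins. So a test for the clique breaks the encryption.

Two things are missing from this example. First, the messages depend on the keys, which a reduction does not know. Fully homomorphic encryption handles this. Second, the keys must be short enough to enumerate, while the scheme as a whole withstands superpolynomial attacks. Thus each party must decrypt using far fewer bits than the security level, and this must remain true when the parties greatly outnumber the bits of the underlying key. Most of the paper concerns this second requirement.

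Before describing the results, we note two limits on their scope. Our assumption is \emph{circular} Ring-LWE, which says that Ring-LWE encryption stays secure when the bits of the key are encrypted under that key. Assumptions of this kind have supported bootstrapping since Gentry's work \cite{gentry,fhew,tfhe,mv}, but they are not known to follow from plain Ring-LWE. Also, our cliques have size $n^{o(1)}$. We therefore do not establish the conjectured threshold at $\sqrt n$, and we say nothing about applications that need polynomially large cliques, such as \cite{br}.

\subsection*{Results and Techniques}

We prove two main results in Section \ref{sec:main}. Suppose that circular Ring-LWE with a single key of dimension $D$ has security $2^{D^\alpha}$, where $\alpha>1/2$. The first result is that no circuit of size $2^{(\log n)^{2\alpha-\eps}}$ detects a planted $k$-clique, even with advantage $n^{-1/3}$, for any
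\[ k\le(\log n)^{c\log\log n/\log\log\log n}. \]
Here $c>0$ is a constant. The second result assumes circular security for keys of several dimensions, and reaches $k= 2^{2^{c\sqrt{\log\log n}}}$. Both hold for $r$-uniform hypergraphs when $\alpha>1-1/r$, with $\alpha r/(r-1)$ in place of $2\alpha$. Exhaustive search takes time $2^{O((\log n)^{r/(r-1)})}$, so the exponent is optimal for every $r$ if $\alpha$ can be taken arbitrarily close to $1$.

The results rest on the delivery lemma of Section \ref{sec:delivery}. We view Ring-LWE decryption as an identity over the integers, rather than modulo the ciphertext modulus. The identity can then be reduced modulo a small prime ideal. A party who knows the key modulo that ideal recovers one slot of the plaintext, provided that it also knows two correction polynomials modulo the ideal. These polynomials have tiny coefficients, so they are much shorter than the plaintext. They are still too long to guess.

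We would like to encrypt the corrections and recurse, but each party depends on all of their coefficients. We therefore store them in the polynomial evaluation data structure of Kedlaya and Umans \cite{ku}. The resulting table remains much shorter than the plaintext, and each party reads only a few of its bits. Recursion now shrinks the table until it fits in one short hint. A fingerprint test ensures that almost all parties reject any incorrect hint.

\subsection*{Additional Related Work}

Unconditional evidence for the hardness of planted clique includes lower bounds for Markov chains \cite{jerrum}, statistical algorithms \cite{fgrvx} and sum-of-squares \cite{bhkkmp}. Hirahara and Shimizu \cite{hs} proved that many forms of the conjecture are equivalent. Juels and Peinado \cite{jp} and Abram et al.\ \cite{abikn} build cryptography from planted graphs. The latter work uses the names of planted vertices as secrets of logarithmic length, and our toy example runs this idea in reverse. The hypergraph version is treated as a separate conjecture \cite{lz,bb}.

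Lattice assumptions are known to imply hardness for several other average-case problems, including learning Gaussian mixtures \cite{clwe,gvv} and solving sparse noisy equations \cite{bbtv}. Wein \cite{wein} surveys both lines of reductions. We know of no published reduction from a standard cryptographic assumption to planted clique in $\G(n,\frac12)$.

The worst-case complexity of signaling has been largely settled since \cite{dughmi}. There is a quasipolynomial-time approximation scheme \cite{mixture}, an FPTAS would imply $\mathrm{P}=\mathrm{NP}$ \cite{bcks}, and a PTAS would refute the exponential time hypothesis \cite{rubinstein}. Those results leave open the planted clique assumption, and with it the hardness of the random instances in \cite{dughmi}.

Several of our ingredients are borrowed. Homomorphic evaluation is from \cite{gentry,gsw}, and the method for erasing the history of a ciphertext is due to Ducas and Stehl\'e \cite{ds}. Plaintext slots and projection to subrings are standard \cite{sv,ghps}. Short decryption hints appear in the work of Brakerski et al.\ \cite{bdgm}. Lin, Mook and Wichs \cite{lmw} combined Ring-LWE with the Kedlaya--Umans structure, which they apply to a database in order to speed up private information retrieval. Our contributions are its recursive application to the decryption process, and the passage from there to the planted clique distribution.

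\section{Preliminaries}

Logarithms are in base $2$. The \emph{distance} between distributions is total variation distance. The \emph{advantage} of a circuit on two distributions is the absolute difference of its acceptance probabilities. Inequalities between growing parameters are asserted for sufficiently large values. The propositions in this section are standard, and are proved in Appendix \ref{app:prelim}.

\subsection{Random Hypergraphs}

Fix a constant $r\ge2$. The hypergraph $\G_r(n)$ has vertex set $[n]$ and contains each $r$-subset as an edge independently with probability $\frac12$. To sample $\G_r(n,k)$, we also choose a uniformly random $k$-set and add all of its $r$-subsets. The case $r=2$ is the usual planted clique problem. A few defects next to the clique are invisible when their locations are unknown.

\begin{prop}\label{prop:hide}
Let $S,W\subseteq[n]$ be disjoint, with $|S|=k$ and $|W|\le m$, where $k+m\le n/2$ and $2^{\ell+1}m^2\le n$. For each $v\in W$, prescribe the presence or absence of at most $\ell$ edges consisting of $v$ and $r-1$ vertices of $S$. Make $S$ a clique, decide all other edges by independent fair coins, and permute the vertices at random. The result is within distance $\sqrt{2^\ell m^2/n}$ of $\G_r(n,k)$.
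\end{prop}

\subsection{Rings and Points}

All ring dimensions are powers of two and at least $2$. Let $R_N=\ZZ[X]/(X^N+1)$, and let $\|f\|$ be the largest absolute value of a coefficient of $f$. A \emph{point} of $R_N$ is a pair $(p,\zeta)$, where $p\equiv1\pmod{2N}$ is prime and $\zeta\in\FF_p$ is one of the $N$ roots of $X^N+1$. Evaluation at a point, $f\mapsto f(\zeta)$, is a ring homomorphism from $R_N$ to $\FF_p$.

\begin{prop}\label{prop:points}
(a) The $j$-th smallest prime $p\equiv1\pmod{2N}$ is at most $(jN)^{O(1)}$.
(b) A nonzero $f\in R_N$ vanishes at no more than $N\log(N\|f\|)$ points.
\end{prop}

We use the following form of the Kedlaya--Umans data structure \cite{ku}. It matters that a single table serves all primes $p$.

\begin{prop}\label{prop:ku}
For every $\gamma>0$ there is a constant $A_0$ such that the following holds for all large integers $\lambda$ and all $N\le2^\lambda$. Every $f\in R_N$ with $\|f\|\le2^\lambda$ can be encoded as a table of at most $N^{1+\gamma}\lambda^{A_0}$ bits. For every point $(p,\zeta)$ with $p\le2^\lambda$, the value $f(\zeta)$ can be computed from at most $\lambda^{A_0}$ bits of the table, whose positions do not depend on $f$. Encoding and evaluation take time $\poly(N,\lambda)$.
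\end{prop}

\subsection{Circular Ring-LWE}\label{sec:rlwe}

Fix a constant $\delta\in(0,1)$. With each dimension $D$ we associate the parameters
\[ \kappa=\lceil D^\delta\rceil,\qquad \Delta=2^\kappa,\qquad q=\Delta^2,\qquad \eta=2^{\log^3D}, \]
and a distribution $\chi_D$ on elements of $R_D$ of norm at most $D$, such as a truncated discrete Gaussian. A \emph{key} is an element $s\sim\chi_D$. A \emph{sample} under $s$ is a pair $(a,as+e)$ over $R_D/qR_D$, with $a$ uniform and $e\sim\chi_D$ \cite{lpr}.

Let $\Gamma=I_2\otimes(1,2,4,\ldots,q/2)$, a matrix with $2$ rows and $2\log q$ columns. A \emph{GSW encryption} of a bit $x$ is $Z+x\Gamma$, where the columns of $Z$ are fresh samples \cite{gsw,fhew}.

\begin{definition}[Circular Instance]
Let $\DD$ be a set of dimensions and let $\beta$ be a bit. Draw an independent key for each dimension in $\DD$. The \emph{hidden string} $w$ consists of $\beta$ and the binary expansions of the coefficients of all keys. For each $D\in\DD$, the \emph{instance} contains $3D\log q$ samples and a GSW encryption of every bit of $w$, all under the key of dimension $D$.
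\end{definition}

Our two assumptions are parametrized by an exponent $\alpha\in(0,1)$.

\begin{assumption}[One key]\label{as:one}
For some $\delta$ and $(\chi_D)$, the following holds for all large $D$, with $\DD=\{D\}$. No circuit of size $2^{D^\alpha}$ has advantage $2^{-D^\alpha}$ or more in distinguishing an instance with $\beta=0$ from an instance with $\beta=1$.
\end{assumption}

\begin{assumption}[Several keys]\label{as:many}
The same holds when $\DD$ consists of all powers of two between $D$ and $2^{D^{1/3}}$.
\end{assumption}

The standard lattice reduction attacks on these parameters take time $2^{D^{1-\delta\pm o(1)}}$, and we know of no attack that exploits the circularity. So both assumptions are plausible for every $\alpha<1$.

If either assumption holds for some $\delta$, then it holds for every smaller $\delta>0$. Indeed, reducing an instance modulo the smaller power of two, and discarding surplus samples and columns, gives exactly an instance for the smaller parameter.

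\section{Delivering Bits to Many Parties}\label{sec:delivery}

Throughout this section, $r$ and $\delta$ are fixed and $\gamma=\delta/(10r)$.

\subsection{Encrypting Functions of the Key}

A \emph{plaintext} in dimension $D$ is an element $\mu\in R_D$ with coefficients in $[0,\Delta)$. A pair $(a,b)$ is a \emph{valid encryption} of $\mu$ if
\[ b-as\equiv\Delta\mu+e\pmod q\qquad\text{for some $e$ with }\|e\|\le\eta. \]
Since $\eta<\Delta/2$, the pair and the key determine $\mu$. From an instance we can encrypt any efficiently computable function of the hidden string, in a way that reveals nothing about the function except its value.

\begin{lemma}\label{lem:enc}
There is a class of \emph{regular} instances, of probability at least $1-2^{-\min\DD}$ for either value of $\beta$, and a randomized algorithm with the following properties. The algorithm takes an instance, a dimension in $\DD$, an integer $n$, and a circuit $C$ mapping hidden strings to plaintexts of that dimension. It runs in time polynomial in $n$ and its input size, and always outputs a valid encryption of $\mu=C(w)$. If the instance is regular, the output is within distance $2^{-n}$ of a distribution $\rho_\mu$ on valid encryptions of $\mu$, which depends only on the instance, $w$, the dimension and $\mu$.
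\end{lemma}

This combines \cite{gentry,gsw,ds}. We give the proof in Appendix \ref{app:enc}.

We will apply the lemma adaptively. A \emph{plan} is a deterministic rule that takes a message, the keys and the ciphertexts produced so far, and specifies the next plaintext. The number of steps and the dimension of each step are fixed in advance. A \emph{transcript} for the message is any sequence of valid encryptions of the specified plaintexts. The rest of this section is deterministic, and its claims hold for every transcript.

\subsection{One Round of Compression}\label{sec:round}

Let $N$ divide $D$. Write $R_D=\ZZ[Y]/(Y^D+1)$, and identify $R_N$ with the subring generated by $X=Y^{D/N}$. Every $f\in R_D$ can be written uniquely as $\sum_{0\le h<D/N}Y^hf_h$ with $f_h\in R_N$. The map $\proj(f)=f_0$ is $R_N$-linear.

Given a ciphertext $(a,b)$, lift its coefficients to integers in $[0,q)$. Its \emph{phase} is the following element of $R_N$, computed without reduction modulo $q$:
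\begin{equation}\label{eq:phase}
\Phi=\proj(b-as)=\proj(b)-\sum_{0\le h<D/N}\proj(aY^h)\,s_h .
\end{equation}
Note that $\|\Phi\|\le2qD^2$. The \emph{share} of the key at a point $(p,\zeta)$ of $R_N$ is the vector $(s_h(\zeta))_h\in\FF_p^{D/N}$. By \eqref{eq:phase}, this share suffices to compute $\Phi(\zeta)$ for every ciphertext.

If $(a,b)$ is a valid encryption of a plaintext $\mu\in R_N$, then
\begin{equation}\label{eq:lift}
\Phi=\Delta\mu+e+qu,\qquad e,u\in R_N,\qquad \|e\|,\|u\|\le\eta .
\end{equation}
The bound on $u$ holds because $\|u\|\le 2D^2+2$. The \emph{corrections} $e$ and $u$ are determined by $\Phi$. Their coefficients have about $\log^3D$ bits, whereas those of $\mu$ have about $D^\delta$ bits. This gap is the source of compression.

\begin{prop}\label{prop:round}
There is a constant $A$ for which the following holds. Let $N$ divide $D$, and let $t=\lfloor D^{\delta/2}\rfloor$. A table $T\in\bits^L$ can be encoded as $\lceil L/(Nt)\rceil$ plaintexts. Any valid encryptions of these plaintexts, together with the key, determine a table $T'$ of length
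\[ L'=\lceil L/(Nt)\rceil\cdot\lfloor ND^{2\gamma}\rfloor . \]
Each bit $T_i$ can be computed from the ciphertexts, one share of at most $(D/N)\log^3D$ bits, and at most $(\log D)^A$ bits of $T'$. The point of the share and the positions read in $T'$ depend only on $i$ and the parameters. All computations take time $\poly(L,D)$.
\end{prop}

\begin{proof}
Take the first $t$ primes congruent to $1$ modulo $2N$. By Proposition \ref{prop:points}(a), each is at most $D^{O(1)}\le\eta$, and their product is $D^{O(t)}\le\Delta$. They give $Nt$ points of $R_N$.

Split $T$ into blocks of $Nt$ bits, padding the last with zeros, and match the positions in each block with these points. Interpolate modulo each prime, and then apply the Chinese remainder theorem to the coefficients. This gives, for each block, a plaintext $\mu\in R_N$ whose value at each point is the corresponding bit.

For each ciphertext, encode the corrections $e$ and $u$ using Proposition \ref{prop:ku} with $\lambda=\log^3D$. This takes at most $2N^{1+\gamma}\lambda^{A_0}\le\lfloor ND^{2\gamma}\rfloor$ bits. Let $T'$ be the concatenation of these encodings, each padded to that length.

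Suppose that position $i$ is matched with $(p,\zeta)$. The share at this point gives $\Phi(\zeta)$, and $2\lambda^{A_0}$ bits of $T'$ give $e(\zeta)$ and $u(\zeta)$. Since $p$ is odd, \eqref{eq:lift} yields
\[ T_i=\mu(\zeta)=\Delta^{-1}\bigl(\Phi(\zeta)-e(\zeta)-q\,u(\zeta)\bigr)\quad\text{in }\FF_p. \qedhere \]
\end{proof}

\subsection{From One Round to Many}

From now on $D=\min\DD$, and we assume that $D=N^r$ for a power of two $N$. For a sufficiently small constant $c_0=c_0(r,\delta)>0$, call $k$ \emph{admissible} if
\[
\log k\le
\begin{cases}
c_0\log^2D/\log\log D&\text{when $\DD$ is as in Assumption \ref{as:one},}\\
2^{c_0\sqrt{\log D}}&\text{when $\DD$ is as in Assumption \ref{as:many}.}
\end{cases}
\]
In both cases $\log k=D^{o(1)}$. Let $B=\lfloor ND^{2\gamma}\rfloor$.

\begin{prop}\label{prop:chain}
For admissible $k$ there is a plan for messages $T\in\bits^k$ with the following properties. A transcript and the keys determine a \emph{residue} $z\in\bits^B$. Each bit $T_i$ can be computed from the transcript, the residue, and a string $\pi_i^0$ of at most $D^{1-1/r+\delta}$ bits that depends only on $i$ and the keys. All computations take time $\poly(k,D)$.
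\end{prop}

\begin{proof}
Apply Proposition \ref{prop:round} to $T$, then to the resulting table $T'$, and so on. The residue is the last table produced. This is a plan, because each table after the first is a function of the keys and earlier ciphertexts.

Position $i$ of the first table \emph{needs} a fixed set of positions in the second table. These need a fixed set in the third, and so on. Let $\pi_i^0$ list the shares for position $i$ and for all needed positions outside the residue. Working backwards from the residue recovers every needed bit, and finally $T_i$. It remains to choose the rounds and count the shares.

\emph{One key.} Every round uses dimensions $D$ and $N$. If the current length $L$ exceeds $Nt$, then $L'\le2LD^{2\gamma}/t\le LD^{-\delta/4}$. Once $L\le Nt$, we perform one last round, which leaves $B$ bits. The number of rounds is therefore
\[ H\le2+\frac{4\log k}{\delta\log D}\le2+\frac{4c_0\log D}{\delta\log\log D}. \]
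The number of shares is at most $H(\log D)^{AH}\le D^{4Ac_0/\delta+o(1)}$. For small $c_0$ this is at most $D^{\delta/2}$.

\emph{Several keys.} While $L>D^2$, let $D'$ be the least power of two that is at least $L^{1-\delta/4}$. Then $D\le D'\le2k$, so $D'\in\DD$. Apply Proposition \ref{prop:round} with both dimensions equal to $D'$. One block suffices, since $D'\lfloor D'^{\,\delta/2}\rfloor\ge L$. Hence
\[ L'\le D'^{\,1+2\gamma}\le L^{1-\delta/10}. \]
There are $O(\log\log k)$ such rounds, and each multiplies the number of needed positions by at most $(\log2k)^A$. Once $L\le D^2$, we finish as in the one-key case, in $O(1)$ rounds. The number of shares is at most $2^{O((\log\log k)^2)}(\log D)^{O(1)}\le D^{O(c_0^2)+o(1)}$. For small $c_0$ this is again at most $D^{\delta/2}$.

In both cases each share has at most $(D/N)D^{o(1)}=D^{1-1/r+o(1)}$ bits, which gives the claimed length.
\end{proof}

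\subsection{The Delivery Lemma}

For hypergraphs, a bit is addressed to a tuple of $r-1$ parties. For graphs, the tuple is a single party and the first step of the following proof is just Proposition \ref{prop:chain}. Set
\[ \ell=\lceil D^{1-1/r+r\delta}\rceil . \]

\begin{lemma}[Delivery]\label{lem:delivery}
Let $k$ be admissible. There is a plan whose messages are bit arrays $M$ indexed by $[k]^{r-1}$, and a decoder $\Dec$ with outputs in $\{0,1,\bot\}$, as follows. The keys determine \emph{seeds} $\pi_1,\ldots,\pi_k\in\bits^\ell$. A transcript $\tau$ and the keys determine a string $\hint(\tau)\in\bits^\ell$. For $I=(i_1,\ldots,i_{r-1})$, write $\pi_I=(\pi_{i_1},\ldots,\pi_{i_{r-1}})$. Every transcript $\tau$ for $M$ satisfies:
\begin{enumerate}
\item[(a)] If $y=\hint(\tau)$, then $\Dec(\tau,I,\pi_I,y)=M_I$ for every $I$.
\item[(b)] If $y\ne\hint(\tau)$, then $\Dec(\tau,I,\pi_I,y)=\bot$ for all but at most $\ell$ tuples $I$.
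\end{enumerate}
The plan, the seeds, the hint and the decoder are computable in time $\poly(k,D)$.
\end{lemma}

\begin{proof}
\emph{Compressing the array.} Let $M^0=M$. For $j=1,\ldots,r-1$, apply Proposition \ref{prop:chain} separately to every line of $M^{j-1}$ in direction $j$. Replace each line by its residue, and call the result $M^j$. Thus $M^j$ is indexed by $[B]^j\times[k]^{r-1-j}$.

The string $\pi_i^0$ does not depend on the line. Therefore, given the transcript and $\pi^0_{i_j}$, the entries of $M^j$ whose indices end in $(i_{j+1},\ldots,i_{r-1})$ determine the entries of $M^{j-1}$ whose indices end in $(i_j,\ldots,i_{r-1})$. By descending induction, $M_I$ can be computed from the transcript, $M^{r-1}$, and $\pi^0_{i_1},\ldots,\pi^0_{i_{r-1}}$.

\emph{The hint.} Let $N'=N^{r-1}$. The array $M^{r-1}$ has $B^{r-1}\le N'D^{\delta/5}\le N'\kappa$ bits. Write them as the binary digits of a plaintext in $R_{N'}\subseteq R_D$. This is the last plaintext of the plan. The hint is the phase $\Phi\in R_{N'}$ of the last ciphertext, which determines $M^{r-1}$ by \eqref{eq:lift}. It lies in the set
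\[ \YY=\{f\in R_{N'}:\|f\|\le2qD^2\}. \]
We encode $\YY$ injectively in $\bits^\ell$, coefficient by coefficient. This is possible because $3\kappa N'\le\ell$.

\emph{The seeds.} Assign to party $i$ the $i$-th prime congruent to $1$ modulo $2N'$, and any $N'/N$ points of $R_{N'}$ with this prime. A share at such a point has $D/N'=N$ entries, each of $O(\log kD)$ bits by Proposition \ref{prop:points}(a). Let $\pi_i$ consist of $\pi_i^0$ and the shares at the points of party $i$. Its length is at most $D^{1-1/r+\delta}+N'D^{o(1)}$, and we pad it to $\ell$ bits.

\emph{The decoder.} Say that party $i$ \emph{accepts} $y\in\YY$ if $y$ and $\Phi$ agree at all points of party $i$. This can be tested from $\tau$ and $\pi_i$. The decoder outputs $\bot$ unless $y$ encodes an element of $\YY$ accepted by all parties in $I$. Otherwise it computes $M_I$ as above, treating $y$ as the phase. It outputs $0$ if this computation meets a malformed value. Property (a) follows.

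For (b), let $y\in\YY$ differ from $\Phi$. By Proposition \ref{prop:points}(b), the element $y-\Phi$ vanishes at no more than $N'\log(4qD^2N')\le3\kappa N'$ points. Each accepting party accounts for $N'/N$ of them, and different parties have different points. So at most $3\kappa N$ parties accept. The number of tuples made of accepting parties is at most $(3\kappa N)^{r-1}\le\ell$.
\end{proof}

\section{Planted Cliques}\label{sec:main}

In this section we prove our two main results.

\begin{theorem}\label{thm:one}
Let $r\ge2$, and suppose that Assumption \ref{as:one} holds with exponent $\alpha>1-1/r$. For every $\sigma<\alpha r/(r-1)$ there is a constant $c>0$ such that the following holds for all large $n$ and all
\[ k\le(\log n)^{c\log\log n/\log\log\log n}. \]
No circuit of size $2^{(\log n)^\sigma}$ distinguishes $\G_r(n)$ from $\G_r(n,k)$ with advantage $n^{-1/3}$ or more.
\end{theorem}

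\begin{theorem}\label{thm:many}
With Assumption \ref{as:many} in place of Assumption \ref{as:one}, the conclusion of Theorem \ref{thm:one} holds for all $k\le2^{2^{c\sqrt{\log\log n}}}$.
\end{theorem}

\begin{corollary}
Suppose that Assumption \ref{as:one} holds for some $\alpha>1/2$. Then no probabilistic polynomial-time algorithm recovers a planted clique of size $k=\lceil\log^3n\rceil$ from $\G(n,\frac12)$ with constant probability. In particular, Assumption 3.2 of \cite{dughmi} holds.
\end{corollary}

\begin{proof}
The graph $\G_2(n)$ contains a $k$-clique with probability at most $n^k2^{-\binom k2}=o(1)$. So running a recovery algorithm and checking its output would be a test with constant advantage. This contradicts Theorem \ref{thm:one} with $r=2$ and $1<\sigma<2\alpha$.
\end{proof}

Both theorems follow from the next lemma, which is unconditional. Given $n$, let $D$ be the largest $r$-th power of a power of two for which $100\ell\le\log n$. Then
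\begin{equation}\label{eq:scale}
\log n=\Theta(\ell)=\Theta(D^\theta),\qquad\text{where }\theta=1-1/r+r\delta .
\end{equation}

\begin{lemma}\label{lem:reduction}
For admissible $k$, there is a randomized $\poly(n)$-time algorithm that maps a circular instance to an $r$-uniform hypergraph on $[n]$. For every regular instance, its output is within distance $n^{-2/5}$ of $\G_r(n)$ if $\beta=0$, and within distance $n^{-2/5}$ of $\G_r(n,k)$ if $\beta=1$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:one} and \ref{thm:many}]
As observed in Section \ref{sec:rlwe}, we may decrease $\delta$. Choose it so that $\theta<\alpha$ and $\sigma\theta<\alpha$. By \eqref{eq:scale} we have $\log D=\Theta(\log\log n)$. So for small $c$, every $k$ in the stated range is admissible.

Suppose that a distinguisher as in the theorem exists for infinitely many $n$. Compose it with Lemma \ref{lem:reduction}, and fix the random coins to their best value. The resulting circuit has size $\poly(n)+2^{O(D^{\sigma\theta})}\le2^{D^\alpha}$. It distinguishes $\beta=0$ from $\beta=1$ with advantage at least
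\[ n^{-1/3}-2n^{-2/5}-2\cdot2^{-D}\ \ge\ 1/n\ \ge\ 2^{-D^\alpha}. \]
This happens for infinitely many $D$, contrary to the assumption.
\end{proof}

\subsection{Proof of Lemma \ref{lem:reduction}}

We follow the toy example from the introduction, except that each vertex has its own transcript and its own guess for the hint. The \emph{active} vertices are the triples
\[ v=(j,x,h)\in[k]\times\bits^\ell\times[4^\ell]. \]
We call $j$ the \emph{part} of $v$, and $x$ its \emph{candidate seed}. There are $m=k8^\ell\le2^{4\ell}$ active vertices. The other $n-m$ vertices are padding. A \emph{base} for $v$ is a tuple $U=(u_1,\ldots,u_{r-1})$ of active vertices whose parts satisfy $i_1<\cdots<i_{r-1}<j$. Write $I(U)$ for the tuple of their parts and $x(U)$ for the tuple of their candidate seeds.

The active vertices are processed in lexicographic order. Each vertex $v$ receives a random bit $g(U,v)$ for each of its bases, a transcript $\tau_v$, and a guess $y_v$. We make the following definitions by induction along this order.
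\begin{itemize}
\item The vertex $v=(j,x,h)$ is \emph{live} if $\beta=1$, $x=\pi_j$, every earlier part contains a chosen vertex, and no earlier vertex of part $j$ is chosen.
\item The vertex $v$ is \emph{chosen} if it is live and $y_v=\hint(\tau_v)$. Each part has at most one chosen vertex.
\item The array $M^v$ has $M^v_{I(U)}=g(U,v)$ whenever $v$ is live and $U$ is a base for $v$ made of chosen vertices. All its other entries are $0$.
\end{itemize}

\begin{algorithm}[h]
\caption{Constructing a Hypergraph from a Circular Instance}
\label{alg:main}
\begin{algorithmic}[1]
\INPUT A circular instance, and integers $n$ and $k$.
\OUTPUT An $r$-uniform hypergraph on $[n]$.
\FOR{each active vertex $v$, in lexicographic order}
\STATE Draw an independent uniform bit $g(U,v)$ for every base $U$ of $v$.
\STATE Produce a transcript $\tau_v$ for $M^v$ under the plan of Lemma \ref{lem:delivery}, using Lemma \ref{lem:enc} for each ciphertext.\label{step:enc}
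\STATE Draw $y_v$ uniformly from $\bits^\ell$.
\STATE For each base $U$ of $v$, compute $\Dec(\tau_v,I(U),x(U),y_v)$. If the result is $\bot$, decide the edge $U\cup\{v\}$ by a fresh fair coin. Otherwise include the edge exactly when the result equals $g(U,v)$.\label{step:edge}
\ENDFOR
\STATE Decide all remaining edges by fresh fair coins, and assign the labels $[n]$ to the vertices at random.
\end{algorithmic}
\end{algorithm}

The reduction is Algorithm \ref{alg:main}. It does not know which vertices are live or chosen, so we first check that it can be carried out.

\begin{prop}
Algorithm \ref{alg:main} can be implemented in time $\poly(n)$.
\end{prop}

\begin{proof}
Only step \ref{step:enc} needs comment. Given $w$, the earlier transcripts and guesses, and the bits $g(\cdot,v)$, one can compute the seeds, the earlier hints and the chosen vertices in time $\poly(n)$. These give $M^v$. Together with the ciphertexts of $\tau_v$ produced so far, they also give the next plaintext of the plan.

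The algorithm knows all of these inputs except $w$. Hard-wiring them yields a circuit in $w$ of size $\poly(n)$, as Lemma \ref{lem:enc} requires. Finally, the instance has size at most $2^{O(D^{1/3})}\le n$, by \eqref{eq:scale}.
\end{proof}

Fix a regular instance and its hidden string. Define the \emph{ideal process} to be Algorithm \ref{alg:main} with each ciphertext drawn exactly from $\rho_\mu$, where $\mu$ is the plaintext specified by the plan. There are $\poly(n)$ ciphertexts. By Lemma \ref{lem:enc}, coupling them one at a time shows that the real and ideal outputs are within distance $\poly(n)2^{-n}$.

Call a pair $(U,v)$ \emph{exposed} if $v$ is live and $U$ is a base for $v$ made of chosen vertices. The \emph{history} consists of all transcripts, all guesses, and the bits $g(U,v)$ of the exposed pairs. It determines which vertices are live and which are chosen.

\begin{prop}\label{prop:ideal}
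Condition on the history of the ideal process. Before the final relabeling, the following hold.
\begin{enumerate}
\item[(a)] The chosen vertices form a clique.
\item[(b)] For each vertex $v$ that is live but not chosen, the history fixes at most $\ell$ edges consisting of $v$ and $r-1$ chosen vertices.
\item[(c)] All other edges are independent fair coins.
\end{enumerate}
\end{prop}

\begin{proof}
In the ideal process, the law of $\tau_v$ depends on the past only through $M^v$. Which pairs $(U,v)$ are exposed is settled before $v$ is processed, and $M^v$ uses only their bits. So the entire history can be generated without drawing any unexposed bit or any fresh coin. Conditioned on the history, those bits and coins are therefore independent and uniform.

Every decoder output in step \ref{step:edge} is a function of the history, and distinct pairs $(U,v)$ give distinct edges. Hence each edge is an independent fair coin unless it comes from an exposed pair on which the decoder does not output $\bot$.

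For an exposed pair, $x(U)=\pi_{I(U)}$, so Lemma \ref{lem:delivery} applies. If $v$ is chosen, the decoder outputs $M^v_{I(U)}=g(U,v)$ and the edge is present. Every $r$-set of chosen vertices arises in this way, which gives (a). If $v$ is not chosen, then $y_v\ne\hint(\tau_v)$. Its exposed pairs have distinct tuples $I(U)$, so the decoder outputs $\bot$ on all but at most $\ell$ of them. This gives (b) and (c).
\end{proof}

We can now finish the proof of Lemma \ref{lem:reduction}. If $\beta=0$, no vertex is live, and the ideal output is exactly $\G_r(n)$.

Suppose that $\beta=1$. Part $j$ has $4^\ell$ vertices with candidate seed $\pi_j$. Each guesses its hint correctly with probability $2^{-\ell}$, whatever happened before. So every part contains a chosen vertex, except with probability at most
\[ k(1-2^{-\ell})^{4^\ell}\le k\exp(-2^\ell)\le1/n . \]
Condition on a history in which this happens. Apply Proposition \ref{prop:hide}, with $S$ the set of chosen vertices and $W$ the set of the other live vertices. Its hypotheses hold by Proposition \ref{prop:ideal} and the bound $2^\ell m^2\le2^{9\ell}\le n^{0.09}$. The conditional output is thus within distance $n^{-0.45}$ of $\G_r(n,k)$. The real output is therefore within distance
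\[ n^{-0.45}+1/n+\poly(n)2^{-n}\le n^{-2/5} \]
of $\G_r(n,k)$, as required. \qed

\section{Conclusion}

Two questions remain. The first is how large the clique can be made. With several keys, our recursion has $O(\log\log k)$ rounds, and each multiplies the length of a seed by a power of $\log k$. A constant loss per round would give $k=2^{(\log n)^{\Omega(1)}}$. Reaching $k=n^{1/2-\eps}$ appears to need a different construction, because we rely on padding to hide the effect of incorrect guesses.

The second is whether circularity can be removed. It enters because the encrypted bits are indexed by the very seeds that decrypt them, and this is also what makes the edges outside the clique uniform. A reduction from plain Ring-LWE would base planted clique on worst-case lattice problems \cite{lpr}.

\appendix

\section{Proof of Lemma \ref{lem:enc}}\label{app:enc}

In this appendix, $D$ denotes the requested dimension and $s$ its key. The proof has two steps. We first compute an encryption of $C(w)$ with small noise, following \cite{gentry,gsw}. We then remove its dependence on $C$, following \cite{ds}.

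\subsection{Step 1}

Let $\mathbf s=(-s,1)$. Say that a matrix $E$ \emph{holds} the bit $x$ with noise $\nu$ if $\mathbf sE\equiv x\,\mathbf s\Gamma+\mathbf e\pmod q$, where every entry of $\mathbf e$ has norm at most $\nu$. The instance contains matrices holding the bits of $w$ with noise $D$. The matrices $0$ and $\Gamma$ hold the two constants.

Let $\Gamma^{-1}(E')$ be the binary decomposition of $E'$. This is a square matrix of polynomials with $0/1$ coefficients such that $\Gamma\cdot\Gamma^{-1}(E')=E'$. If $E$ and $E'$ hold $x$ and $x'$, then
\[ \mathbf s\bigl(\Gamma-E\,\Gamma^{-1}(E')\bigr)\equiv(1-xx')\,\mathbf s\Gamma-x\mathbf e'-\mathbf e\,\Gamma^{-1}(E')\pmod q. \]
So we can evaluate a NAND gate while multiplying the noise by at most $2D\log q+1\le D^3$.

Suppose that $E$ holds $x$ with noise below $q/4$. Let $(a,b)$ be the column of $E$ in the position where $\Gamma$ has $(0,q/2)$. Then $x$ is found by rounding the constant coefficient of $b-as$ modulo $q$. As a function of the bits of $s$, this is a sum of $\poly(D)$ integers of $\log q$ bits, followed by comparisons. It therefore has a NAND circuit of depth $O(\log D)$. Evaluating that circuit on the matrices of the instance \emph{refreshes} $E$: the result holds $x$ with noise $2^{O(\log^2D)}$.

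Write $C$ with NAND gates and evaluate it, refreshing after every gate. The noise always stays below $q/4$. We obtain a matrix holding each binary digit $\mu_{ij}$ of $\mu=\sum_{i<D,\,j<\kappa}\mu_{ij}2^jY^i$. From that matrix take the column in the position where $\Gamma$ has $(0,2^j\Delta)$, and multiply it by $Y^i$. The sum of these columns is a valid encryption of $\mu$ whose noise has norm at most $\eta_0=2^{O(\log^2D)}$.

\subsection{Step 2}

Let $(a_i,a_is+e_i)$, for $i=1,\ldots,J=3D\log q$, be the samples of dimension $D$ in the instance. The maps $\xi\mapsto\sum_i\xi_ia_i$ from $\bits^J$ to $R_D/qR_D$ form a universal hash family, because the difference of two distinct inputs has an entry $\pm1$. By the leftover hash lemma \cite{hill}, the distance from uniform of the image of a uniform $\xi$ is at most $\frac12\sqrt{q^D/2^J}=\frac12q^{-D}$, in expectation over the $a_i$.

Call the instance \emph{regular} if this distance is at most $1/10$ in every dimension of $\DD$. Markov's inequality and a union bound show that regularity fails with probability at most $2^{-\min\DD}$.

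Given a valid encryption of $\mu$, we \emph{wash} it as follows. Apply Step 1 to the circuit that decrypts it, obtaining an encryption of $\mu$ with noise at most $\eta_0$. Then add a uniformly random subset of the $J$ samples. Finally add $(0,f)$, where $f$ has independent uniform integer coefficients in $[-\eta/2,\eta/2)$. The noise is now at most $\eta_0+JD+\eta/2\le\eta$. So washing is a Markov chain on the finite set of valid encryptions of $\mu$, and its definition does not involve $C$.

Suppose that the instance is regular. Conditioned on the subset, the new noise is a translate of $f$, and is within distance $D(\eta_0+JD)/\eta\le1/10$ of $f$. The first component of the ciphertext is determined by the subset, and is within distance $1/10$ of uniform. So from any starting state, one step of the chain is within distance $1/5$ of the law of $(a,as+\Delta\mu+f)$ with $a$ uniform and independent of $f$.

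Any two rows of the transition matrix are therefore within distance $1/2$, and each step at least halves the distance between two distributions. The chain thus has a unique stationary distribution $\rho_\mu$, and is within distance $2^{-n}$ of it after $n$ steps. The algorithm applies Step 1 to $C$ and washes the result $n$ times. \qed

\section{Omitted Preliminaries}\label{app:prelim}

\subsection*{Random Hypergraphs}

\begin{proof}[Proof of Proposition \ref{prop:hide}]
Condition on the labels given to the vertices of $S$. Let $Q$ be the uniform distribution on hypergraphs in which these labels form a clique. The labels of $W$ are given by a uniformly random injection $\phi$ into the other $n-k$ labels. Let $L_\phi$ be the likelihood ratio with respect to $Q$ of the hypergraph conditioned on $\phi$, and let $L=\Ex_\phi L_\phi$.

Take two independent injections $\phi$ and $\phi'$. The expectation $\Ex_Q[L_\phi L_{\phi'}]$ is $0$ if their prescriptions conflict. Otherwise it is $2^z$, where $z$ is the number of edges prescribed by both. Each prescribed edge has exactly one vertex outside the clique, so $z\le\ell\,|\phi(W)\cap\phi'(W)|$.

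Reveal the values of $\phi'$ one at a time. Each lands in $\phi(W)$ with conditional probability at most $m/(n-k-m)\le2m/n$. Hence
\[ \Ex_Q[L^2]\le\left(1+\frac{2^{\ell+1}m}{n}\right)^m\le\exp\left(\frac{2^{\ell+1}m^2}{n}\right)\le1+\frac{2^{\ell+2}m^2}{n}. \]
By the Cauchy--Schwarz inequality, the distance from $Q$ is at most $\frac12\sqrt{\Ex_Q[L^2]-1}\le\sqrt{2^\ell m^2/n}$. Averaging over the labels of $S$ completes the proof.
\end{proof}

\subsection*{Rings and Points}

\begin{proof}[Proof of Proposition \ref{prop:points}]
(a) Linnik's theorem \cite{linnik} states that for every modulus $Q\ge2$, each residue class coprime to $Q$ contains a prime of size at most $Q^{O(1)}$, with an absolute implied constant. Take $Q=2N\cdot2^{\lceil\log j\rceil}\le4jN$, which is a power of two. The classes $1+2Ni$ for $0\le i<j$ are distinct and odd. They therefore supply $j$ distinct primes of the required kind.

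(b) The polynomial $X^N+1$ is irreducible, so $R_N/(f)$ is finite of order $\prod_\omega|f(\omega)|\le(N\|f\|)^N$, where $\omega$ runs over its complex roots. Distinct points have distinct maximal ideals as kernels. If $f$ vanishes at $z$ points, the Chinese remainder theorem maps $R_N/(f)$ onto a product of $z$ fields. Thus $2^z\le(N\|f\|)^N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ku}]
Let $a=\lceil3/\gamma\rceil$, $d=\lambda^a$, and $h=\lceil\log_dN\rceil\le\lambda$. Writing exponents in base $d$ gives an integer polynomial $F$ in $h$ variables, with individual degrees below $d$ and the same coefficients as $f$, such that
\[ f(X)=F\bigl(X,X^d,\ldots,X^{d^{h-1}}\bigr). \]
Let $P=\lambda^3d\le d^{1+\gamma}$. For every prime $p'\le P$, the table stores the values of $F$ on all of $\FF_{p'}^h$. Since $d^{h-1}<N$, its size is at most $P^{h+2}\le N^{1+\gamma}P^3$ bits.

Given a point $(p,\zeta)$, let $\xi\in\{0,\ldots,p-1\}^h$ represent $(\zeta,\zeta^d,\ldots,\zeta^{d^{h-1}})$. The integer $F(\xi)$ is congruent to $f(\zeta)$ modulo $p$, and
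\[ |F(\xi)|\le N\cdot2^\lambda\cdot2^{\lambda dh}\le2^{2\lambda+\lambda^2d}. \]
By Chebyshev's estimate, the product of the primes up to $P$ is at least $2^{P/2}$, which is more than twice this bound. So $F(\xi)$ can be reconstructed from its residues modulo these primes. The residues are the table entries at $\xi\bmod p'$. They occupy at most $P^2$ bits, at positions that do not depend on $f$. Taking $A_0=3(a+3)$ completes the proof.
\end{proof}

\end{document}
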